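\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Top}{top}
\newcommand{\Fu}{\mathcal F^{u}}
\newcommand{\Fs}{\mathcal F^{s}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\tM}{\widetilde M}
\newcommand{\hM}{\widehat M}

\begin{document}

\title[Maximal entropy measures with one-dimensional center]{Maximal entropy measures for transitive partially hyperbolic diffeomorphisms with one-dimensional center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every transitive $C^1$ partially hyperbolic diffeomorphism with one-dimensional center bundle has at most three ergodic measures of maximal entropy, and at most two if it preserves an orientation of the center. Both bounds are sharp. Neither accessibility nor the existence of a center foliation is assumed. If the manifold is the only nonempty closed invariant set saturated by unstable leaves, then either the measure of maximal entropy is unique, or there are exactly two ergodic ones, with nonzero center exponents of opposite signs. This extends a dichotomy of Tahzibi and Cubas for $C^2$ skew products.
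\end{abstract}

\maketitle

\section{Introduction}

By the variational principle, the topological entropy of a continuous map of a compact metric space is the supremum of the entropies of its invariant probability measures. Those which attain it are the measures of maximal entropy, or maximal measures. A transitive Anosov diffeomorphism has exactly one, and so does a transitive $C^\infty$ surface diffeomorphism with positive entropy \cite{BCS}. We ask what transitivity implies when one center direction is added to a uniformly hyperbolic splitting.

\begin{definition}
A diffeomorphism $f$ of a closed manifold $M$ is partially hyperbolic if there is an invariant dominated splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles, with $E^s$ uniformly contracted and $E^u$ uniformly expanded.
\end{definition}

We always assume $\dim E^c=1$, and write $\lambda_c(\mu)$ for the center Lyapunov exponent of an ergodic measure. A set is $u$-saturated, or $s$-saturated, if it is a union of leaves of the strong foliation $\Fu$, or $\Fs$. It is $su$-saturated if it is both.

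Most known results concern compact center leaves. For accessible systems of this kind in dimension three, F.~Rodriguez Hertz, M.~A.~Rodriguez Hertz, Tahzibi and Ures \cite{HHTU} showed that there is either one maximal measure, with zero center exponent, or finitely many ergodic ones, all hyperbolic. Ures, Viana and Yang \cite{UVY} reduced the second alternative to two measures on nilmanifolds other than $\mathbb T^3$. Rocha and Tahzibi \cite{RT} bounded the number in terms of the dynamics on a periodic leaf. Tahzibi and Cubas \cite{TC} replaced accessibility by the hypothesis
\begin{equation}\label{min}
\text{$M$ is the only nonempty closed invariant $u$-saturated set.}
\end{equation}
They treated dynamically coherent $C^2$ diffeomorphisms finitely covered by a skew product with circle fibers over a transitive Anosov homeomorphism. Under \eqref{min} they obtained either a unique maximal measure, with zero center exponent, or exactly two ergodic ones, with exponents of opposite signs. They also mention an argument of Gan and Shi for transitive accessible skew products preserving the center orientation. Crisostomo and Cubas \cite{CC} studied transitive systems with compact center leaves on $\mathbb T^3$, and asked whether these have at most three ergodic maximal measures.

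For noncompact center leaves, dichotomies are known for systems related to Anosov flows \cite{BFT,CP}, and finiteness is known when the stable and unstable entropies differ \cite{MP}.

Our main result assumes only transitivity. In particular it answers the question of \cite{CC}.

\begin{theorem}\label{A}
Let $f$ be a transitive $C^1$ partially hyperbolic diffeomorphism with $\dim E^c=1$. Then $f$ has at most three ergodic measures of maximal entropy. It has at most two in each of the following cases:
\begin{itemize}
\item[(a)] $Df$ preserves an orientation of $E^c$;
\item[(b)] $M$ is the only nonempty closed invariant $su$-saturated set.
\end{itemize}
\end{theorem}

Hypothesis \eqref{min} implies both transitivity and (b), and under it we can say more.

\begin{theorem}\label{B}
Let $f$ be a $C^1$ partially hyperbolic diffeomorphism with $\dim E^c=1$ which satisfies \eqref{min}. Then exactly one of the following holds:
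\begin{itemize}
\item[(1)] $f$ has a unique measure of maximal entropy;
\item[(2)] $f$ has exactly two ergodic measures of maximal entropy $\mu^-,\mu^+$. They satisfy $\lambda_c(\mu^-)<0<\lambda_c(\mu^+)$ and $\supp\mu^-=M$.
\end{itemize}
\end{theorem}

For the skew products of \cite{TC}, the twin measure construction of \cite{HHTU} shows that a unique maximal measure has zero center exponent. So Theorem \ref{B} contains the main theorem of \cite{TC}. In general the unique measure can be hyperbolic, as Anosov diffeomorphisms show.

The bounds in Theorem \ref{A} are attained. Two measures occur for accessible conservative skew products in the second alternative of \cite{HHTU}. The transitive Kan-type skew products of \cite{CGS} have two invariant tori, each carrying a maximal measure with negative center exponent, and the twin construction gives a third measure. The hypotheses are also needed. The product of a hyperbolic toral automorphism with the identity of the circle preserves volume and has uncountably many ergodic maximal measures. Its product with Furstenberg's minimal, non-uniquely ergodic diffeomorphism of $\mathbb T^2$ has two-dimensional center, satisfies \eqref{min}, and again has uncountably many.

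The proofs use neither Margulis families nor the invariance principle. They rest on the following estimate, which has no subexponential factor.

\begin{theorem}\label{C}
Let $f$ be as in Theorem \ref{A}. There is $C>0$ such that for all unstable and stable discs $D^u,D^s$ of radius one and all $n\ge0$,
$$\vol(f^nD^u)\le Ce^{nh_{top}(f)},\qquad \vol(f^{-n}D^s)\le Ce^{nh_{top}(f)}.$$
\end{theorem}

To prove it, we intersect an iterated center-unstable box with a center-stable box, and count the resulting center arcs by their upper endpoints. The estimate is then used as follows. Orbits of length $n$ which pass from one maximal measure to another can choose when to do so. If the choice can be recovered from the orbit, or from the center arc containing it, there are too many of them.

Producing entropy from the choice of a switching time is a known route to uniqueness; see Pavlov \cite{Pav} and the recent work of Lin and Tian \cite{LT} on surfaces. Moving to the endpoint of a center arc is a finite-time version of the twin construction of \cite{HHTU}.

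\section{Partial hyperbolicity and center curves}

From now on $f$ is as in Theorem \ref{A} and $h=h_{top}(f)$. Every statement has a counterpart for $f^{-1}$, which we use freely.

\subsection{Local geometry}
For $*=s,u$, let $\mathcal F^*_r(x)$ be the closed disc of radius $r$ about $x$ in its leaf, and put $\mathcal F^*_r(A)=\bigcup_{x\in A}\mathcal F^*_r(x)$. For a subset $A$ of a strong leaf, $\sep(A)$ is the largest number of points of $A$ at pairwise leaf distance greater than $1$. Strong leaves have bounded geometry. Hence $\vol(A)\le C\sep(A)$, and for each $L$ the set $A$ contains an $L$-separated subset with at least $c_L\sep(A)$ points, where $c_L>0$.

Choose a smooth metric for which $Df|E^s$ and $Df^{-1}|E^u$ are contractions and the three bundles are orthogonal up to an angle $10^{-6}$. Multiply it by a large constant. Then in exponential charts of radius $10^4$, the metric and the splitting are $10^{-5}$-close to the Euclidean metric and a constant orthogonal splitting. The numerical estimates of positions below are read from this linear model.

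A \emph{center arc} is a $C^1$ arc tangent to $E^c$. Center arcs exist through every point by Peano's theorem, but need not be unique. We use the following weak integrability property (see \cite[Theorem 6.1]{HPS} and \cite[Proposition 3.4]{BBI}). If $\sigma$ is a center arc of length at most $200$ and $r\le100$, then $\Fs_r(\sigma)$ and $\Fu_r(\sigma)$ are embedded $C^1$ discs tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$. We call them a \emph{$cs$-sheet} and a \emph{$cu$-sheet}. Points of the strong disc through $\sigma(t)$ have \emph{level} $t$. Transversality gives the following facts, and those with $s$ and $u$ exchanged.
\begin{itemize}
\item[(L1)] A $cs$-sheet meets an unstable disc of radius at most $100$ in at most one point. This defines the \emph{$u$-projection} of nearby points to the sheet.
\item[(L2)] The $u$-projection of a center arc is a center arc, since it lies in the intersection of a $cu$-sheet with a $cs$-sheet.
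\item[(L3)] Through every interior point of a sheet passes a center arc contained in the sheet. The level is strictly monotone along any such arc.
\end{itemize}

\subsection{The orientation cover}
Let $\tM$ be the set of unit vectors of $E^c$. It is a double cover of $M$, possibly disconnected, with involution $\iota$. The natural lift of $f$, still written $f$, preserves the tautological orientation of the center, while $\iota$ reverses it. The words \emph{above}, \emph{below}, \emph{upper} and \emph{lower} refer to this orientation. Subsets of $M$ are identified with their preimages.

Let $\hM$ be the compact space of unit speed center curves $\gamma:\mathbb R\to M$, with the topology of local uniform convergence. Through its velocity, each $\gamma$ is also an upward curve in $\tM$. Its reverse $\check\gamma$ then satisfies $\check\gamma(t)=\iota\gamma(-t)$.

Take $z\in\tM$ whose projection has dense forward and backward orbits. Then $\omega(z)\cup\iota\omega(z)=\tM$. If $\iota z\in\omega(z)$, this gives $\omega(z)=\tM$. So $z\in\omega(z)$ in any case, and likewise $z\in\alpha(z)$. Let $N=\omega(z)=\alpha(z)$.

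If $N=\tM$, put $\Omega=\tM$ and $X=\emptyset$. Otherwise put $\Omega=\tM\setminus\iota N$ and $X=N\cap\iota N$, so that $\tM=\Omega\sqcup X\sqcup\iota\Omega$. In this second case $z\in\Omega$. The set $\Omega$ is the interior of $N$, because the orbit of $\iota z$ misses $N$ and is dense in $\iota N$. In particular $X$ is nowhere dense. As in Brin's argument \cite{Brin}, recurrence of $z$ shows that $\Fs(z)$ and $\Fu(z)$ lie in the open invariant set $\Omega$. Hence $N$, $\Omega$ and $X$ are $su$-saturated. In both cases $f$ is transitive on $\Omega$, and the names of $\Omega$ and $\iota\Omega$ may be exchanged.

\begin{definition}
A point $x\in X$ is a positive fold if some $\gamma\in\hM$ with $\gamma(0)=x$ satisfies $\gamma(t)\in\Omega$ and $\gamma(-t)\in\iota\Omega$ for all small $t>0$. Negative folds are defined by exchanging $\Omega$ and $\iota\Omega$.
\end{definition}

Both notions are invariant under $f$ and $\iota$, so they make sense in $M$. In cases (a) and (b) of Theorem \ref{A} the set $X$ is empty and there are no folds.

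\begin{lemma}\label{fold}
The positive folds and the negative folds form disjoint $su$-saturated sets which are open in $X$. At a fold, the defining property holds along every center curve. Moreover, let $\gamma\in\hM$.
\begin{itemize}
\item[(1)] Unless $\gamma(0)$ is a negative fold, $\gamma$ or $\check\gamma$ meets $\Omega$ at positive parameters arbitrarily close to $0$.
\item[(2)] Unless $\gamma(0)$ is a positive fold, $\gamma$ or $\check\gamma$ meets $\Omega$ at negative parameters arbitrarily close to $0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\gamma$ exhibit $x$ as a positive fold. A point near $x$ lies in $\Omega$, $X$ or $\iota\Omega$ according as its $u$-projection to the $cs$-sheet of $\gamma$ has positive, zero or negative level. This level increases along upward center arcs, which gives openness, disjointness and independence of the curve. Saturation follows by using center arcs inside the two sheets of $\gamma$.

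Suppose the conclusion of (1) fails. Then $\gamma((0,\epsilon))\subset\iota N$ and $\gamma((-\epsilon,0))\subset N$ for some $\epsilon>0$. The $su$-saturation of an open center arc is a neighborhood of that arc. So the two arcs lie in $\iota\Omega$ and $\Omega$ respectively, and $\gamma(0)$ is a negative fold. Item (2) is symmetric.
\end{proof}

\subsection{The two sides of an ergodic measure}
The map $f$ induces a homeomorphism $\hat f$ of $\hM$, determined by
$$f^n(\gamma(t))=(\hat f^n\gamma)(\tau^n_\gamma(t)),$$
where $\tau^n_\gamma$ is an increasing homeomorphism of $\mathbb R$ fixing $0$. For each ergodic measure $\mu$, fix an ergodic lift under $\gamma\mapsto\gamma(0)$. This lift and its image under $\gamma\mapsto\check\gamma$ are the two \emph{sides} of $\mu$. They may coincide.

\begin{definition}
A side $\hat\mu$ of $\mu$ is forward absorbing if $\lambda_c(\mu)\le0$ and there are arbitrarily small $t>0$ with
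\begin{equation}\label{abs}
\limsup_{m\to\infty}\frac1m\sum_{n<m}\hat\mu\{\gamma:\tau^n_\gamma(t)\le t\}\ge\frac12 .
\end{equation}
It is backward absorbing if it is forward absorbing for $f^{-1}$.
\end{definition}

\begin{lemma}\label{sides}
Every side is forward or backward absorbing.
\end{lemma}

\begin{proof}
If $\lambda_c(\mu)<0$, then at almost every point all sufficiently short center arcs shrink to zero under iteration, by uniform continuity of $\log\|Df|E^c\|$. This gives \eqref{abs}. The case $\lambda_c(\mu)>0$ is symmetric. If $\lambda_c(\mu)=0$, use the identity $\hat\mu\{\tau^n_\gamma(t)>t\}=\hat\mu\{\tau^{-n}_\gamma(t)<t\}$, which follows from invariance.
\end{proof}

For a function $\psi$ on $M$ write $\psi_w=\frac1w\sum_{j=0}^{w-1}\psi\circ f^{-j}$.

\begin{lemma}\label{window}
Let $\hat\nu$ be a forward absorbing side of $\nu$, and let $\psi$ be Lipschitz with $\int\psi\,d\nu=1$. There is $t\in(0,1)$ such that, for every large $w$, there are infinitely many $\ell$ with
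$$\hat\nu\big\{\gamma:\ \tau^\ell_\gamma(t)<1\text{ and }\psi_w(f^\ell\gamma(s))>\tfrac34\text{ for all }s\in[0,t]\big\}>\tfrac13 .$$
\end{lemma}

\begin{proof}
Consider $F(\gamma,s)=(\hat f\gamma,\tau^1_\gamma(s))$ on $\hM\times[0,\infty]$. An ergodic measure $\Pi$ over $\hat\nu$ is carried by an invariant measurable graph $g:\hM\to[0,\infty]$. Indeed, if $\Pi_\gamma$ are its conditional measures, then $(\gamma,s)\mapsto\Pi_\gamma([0,s])$ is invariant, hence constant, and so $\Pi_\gamma$ is a Dirac mass. By ergodicity of $\hat\nu$, invariant graphs are totally ordered modulo null sets.

Choose $C$ with $|\psi(x)-\psi(y)|\le C\min(d(x,y),1)$. Call an invariant graph \emph{large} if $C\int\min(g,1)\,d\hat\nu\ge1/4$. For $t$ small enough, every large graph satisfies $\hat\nu\{g\le t\}\le1/8$. Otherwise there are large graphs $g_j$ with $\hat\nu\{g_j\le1/j\}>1/8$. Their infimum is large, by the total order. It also vanishes on a set of positive measure, hence almost everywhere, which is absurd.

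Fix such a $t$ satisfying \eqref{abs}. The Ces\`aro averages of $F^n_*(\hat\nu\times\delta_t)$ have an invariant limit point $\Pi$ with $\Pi\{s\le t\}\ge1/2$. The ergodic components on graphs which are not large contribute at least $3/8$ to this mass. For each of them the continuous function $\Psi(\gamma,s)=\psi(\gamma(0))-C\min(s,1)$ has integral greater than $3/4$. By the ergodic theorem, for large $w$ the open set
$$\Big\{s<1,\ \frac1w\sum_{j<w}\Psi\circ F^{-j}>\frac34\Big\}$$
has $\Pi$-measure greater than $1/3$. The same is then true of $F^\ell_*(\hat\nu\times\delta_t)$ for infinitely many $\ell$. Since $\psi(\gamma(r))\ge\Psi(\gamma,s)$ for $0\le r\le s$, the lemma follows.
\end{proof}

\section{Growth of strong leaves}

In this section we prove Theorem \ref{C}. An unstable disc $D$ is \emph{slow} if $\sep(f^nD)=O(e^{nh})$, and a point $x$ is \emph{$u$-slow} if $\Fu_{100}(x)$ is slow. Slow stable discs and $s$-slow points are defined using $f^{-1}$. These notions are the same in $M$ and in $\tM$.

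\begin{lemma}\label{slow}
Every nonempty closed invariant $u$-saturated set $Y$ contains a $u$-slow point.
\end{lemma}

\begin{proof}
Suppose not. For each $x\in Y$ there are arbitrarily large $n$ such that $f^n\Fu_{100}(x)$ contains at least $2e^{nh}$ points which are $1000$-separated. By continuity of $\Fu$ and compactness, we find $n_0$ with the following property. For each $x\in Y$ there is $1\le n(x)\le n_0$ such that $f^{n(x)}\Fu_{200}(x)$ contains at least $2e^{n(x)h}$ discs of radius $200$ at mutual leaf distance greater than $500$.

Repeat this construction in each new disc, and stop each branch when its total time first reaches $m$. Give a branch of total time $n$ the weight $e^{-nh}$. Each subdivision at least doubles the weight, and each branch has at least $m/n_0$ subdivisions. So there are at least $2^{m/n_0}e^{mh}$ branches. Points on different branches start at leaf distance at most $400$ and later exceed $500$. At some time their leaf distance therefore lies between $400/\|Df\|$ and $400$. They are thus $(m+n_0,\epsilon)$-separated for a fixed $\epsilon>0$. This gives $h\ge h+(\log2)/n_0$, a contradiction.
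\end{proof}

\subsection{Boxes and strands}
We work in $\tM$. A \emph{$cu$-box} is a sheet $R=\Fu_r(\sigma)$ with \emph{width} $r\in[20,100]$ and \emph{height} $|\sigma|\le1$. Its \emph{top}, written $\Top R$, is the unstable disc through the upper end of $\sigma$. Its \emph{midpoint} is that of $\sigma$, and its \emph{cell} is the open ball of $\tM$ of radius $|\sigma|/10$ about the midpoint. We put $R^\circ=\Fu_{r/2}(\sigma)$ and $R^{\circ\circ}=\Fu_{r/4}(\sigma)$. The same terms apply to $cs$-boxes $S$. Widths are $100$ unless stated otherwise.

An \emph{$n$-strand} of $(R,S)$ is a connected component of $R\cap f^{-n}S$ which meets $R^\circ\cap f^{-n}S^\circ$. Let $Z_n(R,S)$ be the number of $n$-strands.

\begin{lemma}\label{strand}
We have
\begin{equation}\label{ends}
Z_n(R,S)\le\#(\Top R\cap f^{-n}S)+\#(f^nR\cap\Top S).
\end{equation}
The terms on the right are at most $\sep(f^n\Top R)$ and $\sep(f^{-n}\Top S)$. If $D$ is an unstable disc in the cell of $R$ and $E$ is a stable disc in the cell of $S$, then
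\begin{equation}\label{transfer}
\#(D\cap f^{-n}S^{\circ\circ})\le Z_n(R,S),\qquad \#(E\cap f^nR^{\circ\circ})\le Z_n(R,S).
\end{equation}
\end{lemma}

\begin{proof}
By transversality a strand is a compact center arc, possibly a point. A center arc in a box which meets the box of half width cannot reach the lateral boundary. So the upper end of a strand lies in $\Top R$ or in $f^{-n}\Top S$. This proves \eqref{ends}, and the next assertion follows from (L1).

The $s$-projection to $R$ of a point of $D\cap f^{-n}S^{\circ\circ}$ lies in $R^\circ\cap f^{-n}S^\circ$, hence on a strand. If two points project to the same strand, both lie in the $cs$-sheet over that strand, and they coincide by (L1). The second inequality is symmetric.
\end{proof}

\begin{lemma}\label{spread}
Let $S$ be a $cs$-box with slow top. Suppose that
\begin{equation}\label{good}
\#(\Fu_{100}(z)\cap f^{-n}S)=O_z(e^{nh})
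\end{equation}
for a dense set of $z\in\tM$. Then every point of the cell of $S$ has a neighborhood in which all stable discs are slow, with a common constant.
\end{lemma}

\begin{proof}
Every point of $\tM$ lies in the cell of a $cu$-box of height one whose top is centered at a point satisfying \eqref{good}. To see this, go up a center distance $1/2$, move slightly to such a point, and take a center arc of length one going down from it. Choose finitely many such boxes $R_i$ whose cells cover $\tM$. By \eqref{ends}, $Z_n(R_i,S)=O(e^{nh})$.

Let $E$ be a small stable disc near the given point. It lies in a concentric disc $E'$ of fixed larger radius inside the cell of $S$. For large $n$ we have $\Fs_1(f^{-n}E)\subset f^{-n}E'$. The unit stable disc about any point meets some $R_i^{\circ\circ}$. Hence by \eqref{transfer},
\[\sep(f^{-n}E)\le C\sum_i\#(E'\cap f^nR_i^{\circ\circ})\le C\sum_iZ_n(R_i,S).\qedhere\]
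\end{proof}

\subsection{Proof of Theorem \ref{C}}\

\noindent\textbf{Step 1:} \textit{One box satisfying the hypotheses of Lemma \ref{spread}.}
Let $Y$ be the closure of the set of positive folds, or $Y=M$ if there are none. By Lemma \ref{fold}, $Y$ is invariant and $su$-saturated, and does not contain folds of both signs. By Lemma \ref{slow} it contains a $u$-slow point $x$ and an $s$-slow point $y$. Exchanging $f$ with $f^{-1}$ and $\Omega$ with $\iota\Omega$ if necessary, we may assume that either $x$ is not a fold, or $x$ and $y$ are both negative folds.

Let $S'$ be a $cs$-box with top centered at a lift of $y$, and let $S=(S')^{\circ\circ}$, a box of width $25$. Let $R$ be any $cu$-box with top centered at a lift of $x$. By Lemma \ref{strand}, $\#(D\cap f^{-n}S)=O(e^{nh})$ for each unstable disc $D$ in the cell of $R$. So \eqref{good} holds at all sufficiently high iterates of any point of this cell. By Lemma \ref{fold} we can choose $R$ with midpoint in $\Omega$. Then \eqref{good} holds on a dense subset of $\Omega$.

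If $x$ is not a fold, the same argument applies to $\iota\Omega$. In the other case, take the height of $S'$ so small that $S'\subset N$. Then unstable discs in $\iota\Omega$ do not meet $f^{-n}S$ at all.

\medskip
\noindent\textbf{Step 2:} \textit{Slow points are dense.}
By Lemma \ref{spread}, there is a slow stable disc centered at a point whose backward orbit is dense in $M$. Its high backward iterates are $s$-slow, so $s$-slow points are dense. In particular some $s$-slow point is not a fold. Using this point in Step 1 for $f^{-1}$, we find that $u$-slow points are dense too.

\medskip
\noindent\textbf{Step 3:} \textit{Uniformity.}
Now \eqref{good} holds on a dense set for every $cs$-box, and the cells of the $cs$-boxes with slow top cover $\tM$. Lemma \ref{spread} and compactness give a uniform bound for all stable discs of some fixed radius. By symmetry and a covering argument, for every $L$ there is $C_L$ such that
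\begin{equation}\label{U}
\sep(f^n\Fu_L(x))\le C_Le^{nh},\qquad\sep(f^{-n}\Fs_L(x))\le C_Le^{nh}
\end{equation}
for all $x$ and all $n\geq 0$. \qed

\begin{corollary}\label{Z}
There is $C$ such that $Z_n(R,S)\le Ce^{nh}$ for all boxes $R,S$ and all $n\ge 0$.
\end{corollary}

\section{Measures of maximal entropy along unstable leaves}

Let $\cE$ be the set of ergodic measures of maximal entropy of $f:M\to M$. The map $f$ is entropy expansive \cite{DFPV}. Hence $\cE\neq\emptyset$, and $h_\mu(f,\cP)=h_\mu(f)$ for every finite partition $\cP$ of sufficiently small diameter \cite{Bow}.

\subsection{Entropy along the unstable foliation}
We use the partitions of \cite{HHW,Yang}. Given $\mu\in\cE$, fix such a partition $\cP$, of diameter $\delta<1/(10\|Df\|)$, with
$$\mu\{x:B(x,r)\not\subset\cP(x)\}\le Cr\quad\text{for all }r>0.$$
It can be generated by finitely many balls $B(x_i,r_i)$, where $r\mapsto\mu(B(x_i,r))$ is differentiable at $r_i$. Put
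$$\xi_0(x)=\cP(x)\cap\Fu_1(x),\qquad\xi=\xi_0\vee\bigvee_{k\ge0}f^k\cP .$$
Then $\xi$ is a measurable partition and $f^{-1}\xi=\xi\vee f^{-1}\cP$. Summing the boundary estimate along backward orbits gives $\mu\{x:\Fu_r(x)\not\subset\xi(x)\}\le C'r$. So the bounded function $v(x)=\vol\xi(x)$ has integrable logarithm.

The unstable entropy of $\mu$ is $h^u_\mu=H_\mu(f^{-1}\cP\,|\,\xi)$. Let $\cE^u$ be the set of $\mu\in\cE$ with $h^u_\mu\ge h$.

Let $Y$ be a closed invariant $su$-saturated set. We say that $\mu$ is \emph{isolated in $Y$} if $\hat\mu$-almost every $\gamma$ satisfies $\gamma(0)\in Y$ and $\gamma(t)\notin Y$ for all small $t\ne0$.

The first case of the next lemma is due to Ledrappier and Young \cite{LY} in class $C^2$; see \cite{GTY} for class $C^1$. We give a direct proof covering both cases.

\begin{lemma}\label{LY}
Let $\mu\in\cE$. If $\lambda_c(\mu)\le0$, or if $\mu$ is isolated in some $Y$, then $\mu\in\cE^u$.
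\end{lemma}

\begin{proof}
Fix $\epsilon>0$. For a typical $\gamma$ put $x=\gamma(0)$. Let $y\in\supp\mu$ satisfy $d(x,y)\le e^{-\epsilon n}$, and let $z$ be the $u$-projection of $y$ to the $cs$-sheet of $\gamma$. Then
\begin{equation}\label{track}
\max_{0\le j\le n}d(f^jx,f^jz)\longrightarrow0\quad\text{as }n\to\infty,\text{ uniformly in }y.
\end{equation}
If $\lambda_c(\mu)\le0$, this holds because for large $n$ the first $n$ iterates of a center arc of length $2e^{-\epsilon n}$ at $x$ are shorter than $e^{-\epsilon n/2}$. If $\mu$ is isolated in $Y$, it holds because $z\in Y$, so that $z$ has level $0$ for large $n$.

By partitioning transversals into small pieces with null boundary, we approximate $\xi_0$ from below by finite partitions $\mathcal R\ge\cP$ with the following property. For almost every $x$ there is $\rho(x)>0$ such that every $y\in\cP(x)$ whose unit unstable disc passes within $\rho(x)$ of $x$ belongs to $\mathcal R(x)$. Choose $\mathcal R$ and $m$ with
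$$H_\mu\Big(f^{-1}\cP\,\Big|\,\mathcal R\vee\bigvee_{k=0}^mf^k\cP\Big)<h^u_\mu+\epsilon .$$

Let $\mathcal A_n$ be a partition of $\supp\mu$ into $O(e^{\epsilon n\dim M})$ sets of diameter at most $e^{-\epsilon n}$, and put $\mathcal A_{n,j}=\mathcal A_n\vee\bigvee_{i=0}^jf^{-i}\cP$. Suppose $y\in\mathcal A_{n,j}(x)$, where $j\le n$, and the maximum in \eqref{track} is less than $\min(\delta,\rho(f^jx))$. By induction $f^iz\in\Fu_{3\delta}(f^iy)$ for $i\le j$, and so $f^jy\in\mathcal R(f^jx)$. Thus, outside a set of $x$ whose measure tends to zero uniformly in $j\le n$, the atom $\mathcal A_{n,j}(x)$ lies in one element of $f^{-j}\mathcal R$. It follows that $\max_{j\le n}H_\mu(f^{-j}\mathcal R\,|\,\mathcal A_{n,j})\to0$. The chain rule gives
\begin{align*}
nh\le H_\mu(\mathcal A_{n,n})&\le\epsilon n\dim M+O(1)+\sum_{j=m}^{n-1}H_\mu(f^{-j-1}\cP\,|\,\mathcal A_{n,j})\\
&\le n(\epsilon\dim M+h^u_\mu+\epsilon)+o(n).
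\end{align*}
Let $n\to\infty$ and then $\epsilon\to0$.
\end{proof}

\subsection{Lower bounds}
For measures in $\cE^u$, Theorem \ref{C} yields a lower bound of the same order.

\begin{lemma}\label{gibbs}
Let $\mu\in\cE^u$ and $\theta>0$. There is $c>0$ such that for all $k$, all sets $G_1,\dots,G_k$ of measure at least $\theta$ and all $n_1,\dots,n_k\ge0$, some unit unstable disc $D$ satisfies
$$\sum_{i=1}^ke^{-n_ih}\sep\big(f^{n_i}(D\cap G_i)\big)\ge ck .$$
\end{lemma}

\begin{proof}
Let $\mu_x$ be the conditional measure on $\xi(x)$. Put $p_n(x)=\mu_x((f^{-n}\xi)(x))$ and $g_n=\log(v\circ f^n)-\log p_n-nh$. Summing over the atoms of $f^{-n}\xi$ in each atom of $\xi$, we get
$$\int e^{g_n}d\mu\le e^{-nh}\sup_x\vol(f^n\xi(x))\le C.$$
On the other hand $-\int\log p_n\,d\mu=nh^u_\mu$, so $\int g_n\,d\mu\ge\int\log v\,d\mu$. Therefore $g_n$ is bounded in $L^1(\mu)$. Consequently there is $C_\theta$ such that each set
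$$G_i'=\{x\in G_i:\ p_{n_i}(x)\le C_\theta e^{-n_ih},\ v(f^{n_i}x)\ge1/C_\theta\}$$
has measure at least $\theta/2$.

Choose $x$ with $\sum_i\mu_x(G'_i)\ge k\theta/2$, and let $D=\Fu_1(x)$. The set $f^{n_i}(D\cap G_i')$ meets at least $\mu_x(G_i')e^{n_ih}/C_\theta$ atoms of $\xi$ of volume at least $1/C_\theta$. A unit disc meets a bounded number of such atoms, and the lemma follows.
\end{proof}

The bound passes to other unstable discs along center arcs which are short at the first and last times, whatever their length in between.

\begin{lemma}\label{count}
Let $\hat\mu$ be a side of $\mu\in\cE^u$ and let $\theta>0$. There is $c>0$ with the following property. Let $\hat\mu(G)\ge\theta$, let $n\ge0$, and let $D$ be a unit unstable disc. Suppose that for each $\gamma\in G$ we are given
$$z_\gamma\in D\cap\Fs_2(\gamma(s_\gamma)),\qquad 0\le s_\gamma\le1,\qquad\tau^n_\gamma(s_\gamma)\le1 .$$
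Then $\sep\{f^nz_\gamma:\gamma\in G\}\ge ce^{nh}$.
\end{lemma}

\begin{proof}
By Lemma \ref{gibbs} there are at least $ce^{nh}$ curves in $G$ whose base points lie in one unit unstable disc and have $100$-separated $n$-th iterates. Let $\gamma,\gamma'$ be two of them, and suppose that $f^nz_\gamma$ and $f^nz_{\gamma'}$ are at leaf distance at most $1$.

Let $\alpha$ be the path from $z_\gamma$ to $\gamma(s_\gamma)$ along a stable geodesic, followed by the part of $\gamma$ leading to $\gamma(0)$. Both $\alpha$ and $f^n\alpha$ have length at most $3$. Let $\alpha_0$ be the $u$-projection of $\alpha$ to $\Sigma=\Fs_{100}(\gamma'([-100,100]))$. It runs from $z_{\gamma'}$ to $\gamma'(0)$ in the interior of $\Sigma$. Let $\alpha_n$ be the $u$-projection of $f^n\alpha$ to the corresponding sheet of $\hat f^n\gamma'$. It starts at $f^nz_{\gamma'}$ and stays within unstable distance $10$ of $f^n\alpha$.

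The path $f^{-n}\alpha_n$ is continuous in the immersed manifold $\bigsqcup_t\Fs(\gamma'(t))$, and starts at $z_{\gamma'}\in\Sigma$. By (L1) it equals $\alpha_0$ for as long as it remains in $\Sigma$. Since $\alpha_0$ stays in the interior, the two paths coincide. Hence $f^n\gamma(0)$ and $f^n\gamma'(0)$ are at leaf distance at most $10$, a contradiction.
\end{proof}

\subsection{Unstable leaves cannot lead to a second measure}

\begin{lemma}\label{branch}
Let $\mu\in\cE^u$, $\mu(A)>0$ and $L,c>0$. There are no integers $\ell_i\to\infty$ and sets $F_i\subset M$ such that
\begin{itemize}
\item[(i)] $\sep(F_i\cap f^{\ell_i}\Fu_L(x))\ge ce^{\ell_ih}$ for all $i$ and all $x\in A$;
\item[(ii)] for each $j$, the set $F_i$ misses $\Fu_1(f^{\ell_j}\Fu_L(A))$ when $i$ is large.
\end{itemize}
\end{lemma}

\begin{proof}
Pass to a subsequence so that $\ell_i$ increases and (ii) holds for all $i>j$. Given $k$, let $n=\ell_k$. Apply Lemma \ref{gibbs} with $n_i=n-\ell_i$ and $G_i=f^{-n_i}A$, obtaining $D=\Fu_1(x_0)$. Choose a largest $(2L+1)$-separated subset of $f^{n_i}D\cap A$, and apply (i) at each of its points. This gives a $1$-separated subset of $F_i\cap f^n\Fu_{L+1}(x_0)$. By (ii) the union of these $k$ sets is still $1$-separated. It has at least $c'ke^{nh}$ points, with $c'>0$ independent of $k$. For large $k$ this contradicts \eqref{U}.
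\end{proof}

Let $K^u_\mu$ be the closure of the union of the unstable leaves through $\supp\mu$, and define $K^s_\mu$ in the same way. We say that a side \emph{avoids} a closed invariant set $K$ if for almost every $\gamma$ there is $\epsilon>0$ with
\begin{equation}\label{avoid}
\Fs_1(\gamma((0,\epsilon)))\cap K=\emptyset .
\end{equation}
The set of curves admitting such an $\epsilon$ is mapped into itself by $\hat f^{-1}$, so its measure is $0$ or $1$.

\begin{proposition}\label{nb}
Let $\mu\ne\nu$ belong to $\cE^u$.
\begin{itemize}
\item[(a)] There are no $L$ and sets $A,B$, with $\mu(A)>0$ and $\nu(B)>0$, such that for each $x\in A$ some unit disc in $\Fu_L(x)$ meets $\Fs_1(y)$ for all $y\in B$.
\item[(b)] Every forward absorbing side $\hat\nu$ of $\nu$ avoids $K^u_\mu$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose a Lipschitz function $\psi$ with $\int\psi\,d\mu=0$ and $\int\psi\,d\nu=1$. We apply Lemma \ref{branch} with $F_i=\{\psi_{w_i}>1/2\}$, where $w_i\to\infty$. By Egorov's theorem, any set $A$ of positive $\mu$-measure can be reduced so that $\psi_w\to0$ uniformly on it. Condition (ii) then follows from backward contraction of unstable discs. It remains to obtain (i) when (a) or (b) fails.

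Suppose (a) fails. For large $w$ and every $\ell$, the curves with $\gamma(0)\in B$ and $\psi_w(f^\ell\gamma(0))>3/4$ have measure at least $\nu(B)/2$ for either side of $\nu$. If $\ell$ is much larger than $w$, then $\psi_w>1/2$ on $f^\ell\Fs_1(\gamma(0))$. Lemma \ref{count} with $s_\gamma=0$ gives (i).

Suppose (b) fails, and take $t$ from Lemma \ref{window}. For almost every $\gamma$, the set $K^u_\mu$ meets $\Fs_1(\gamma((0,t)))$. Transverse intersections persist. So there are a neighborhood $\widehat B$ of $\gamma$, a nonempty relatively open set $A\subset\supp\mu$ and a number $L$ with the following property. For each $x\in A$, some unit disc in $\Fu_L(x)$ meets $\Fs_2(\gamma'((0,t)))$ for all $\gamma'\in\widehat B$. Finitely many of the sets $\widehat B$ cover measure $9/10$. One of them therefore meets the set of Lemma \ref{window} in measure at least some $\theta>0$, along a sequence $(w_i,\ell_i)$ with $w_i\to\infty$ and $\ell_i-w_i\to\infty$. Lemma \ref{count} again gives (i).
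\end{proof}

\section{Support of maximal measures}

The next proposition is the main step. The set $K$ acts in it as a barrier, which lets us recover a switching time from a strand.

\begin{proposition}\label{incl}
Let $\hat\mu$ be a forward absorbing side of $\mu\in\cE$ which avoids a closed invariant $u$-saturated set $K$. Then every point of $K$ which is not a fold belongs to $\supp\mu$.
\end{proposition}

\begin{proof}
We work in $\tM$. By Lemma \ref{LY}, $\mu\in\cE^u$.

\medskip
\noindent\textbf{Step 1:} \textit{An open set from which many orbits follow $\hat\mu$.}
Choose $b\in(0,1)$ such that the set $\widehat B$ of curves satisfying \eqref{avoid} with $\epsilon=b$ has measure greater than $9/10$. Choose $t<b/1000$ satisfying \eqref{abs}. Cutting $\tM$ into finitely many small pieces, we find points $a,a'$, a number $\theta>0$ and a set $\cT\subset\mathbb N$ of positive upper density with the following property. For $\ell\in\cT$, the set $G_\ell$ of curves with $\gamma(0)\in\supp\mu$ and
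$$d(\gamma(0),a)<\tfrac t{100},\quad d(f^\ell\gamma(0),a')<\tfrac t{100},\quad\tau^\ell_\gamma(t)\le t,\quad\hat f^\ell\gamma\in\widehat B$$
has measure at least $\theta$. We discard finitely many elements of $\cT$ whenever we need $\ell$ to be large.

Let $V$ be the ball of radius $t/100$ about a point at center distance $t/2$ above $a$. For $z\in V$ and $\gamma\in G_\ell$, the disc $\Fu_1(z)$ meets the $cs$-sheet of $\gamma$ at a point $z_\gamma$ of level in $(t/4,3t/4)$. By Lemma \ref{count},
\begin{equation}\label{entry}
\sep\{f^\ell z_\gamma:\gamma\in G_\ell\}\ge ce^{\ell h}\qquad(z\in V,\ \ell\in\cT).
\end{equation}

Let $S$ be a $cs$-box with midpoint $a'$ and height $b/5$. In the $cs$-sheet of $\gamma$, take a center arc rising from level $0$ to $z_\gamma$. Apply $f^\ell$ to it and $u$-project the result to $S$. We call the resulting arc a \emph{root}. It lies within $5t$ of $a'$, and its upper end is $f^\ell p$ for some $p\in\Fu_2(z)$. Let $P_\ell(z)$ be the set of these points $p$, and choose one curve $\gamma$ and one root for each. By \eqref{entry}, $\#P_\ell(z)\ge ce^{\ell h}$.

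A \emph{free arc} is a subarc of a center arc obtained by continuing a root upward inside $S$. Its $u$-projection $\alpha$ to the $cs$-sheet of $\hat f^\ell\gamma$ is at unstable distance at most $1$ from it. The interior points of $\alpha$ have levels in $(0,b)$, and lie within stable distance $1/2$ of $\hat f^\ell\gamma$. Hence
\begin{equation}\label{free}
\Fs_{1/2}(\operatorname{int}\alpha)\cap K=\emptyset .
\end{equation}

\medskip
\noindent\textbf{Step 2:} \textit{The barrier.}
Suppose that $y\in K$ is not a fold and $d(y,\supp\mu)>100\kappa$, where $0<\kappa<10^{-3}$. We may assume that $V$ meets $\Omega$. By Lemma \ref{fold} there are lifts $y^\pm$ of $y$, numbers $d^\pm\in(0,\kappa)$ and points $w^\pm\in\Omega$ such that $w^+$ is at center distance $d^+$ above $y^+$, and $w^-$ is at center distance $d^-$ below $y^-$. For all large $i$ and every free arc $\sigma$ we have:
\begin{itemize}
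\item[$(*)$] if the lower end of $f^{-i}\sigma$ is within $d^-/20$ of $w^-$, or its upper end is within $d^+/20$ of $w^+$, then $f^{-i}\sigma$ is shorter than $3\kappa$.
\end{itemize}
Indeed, $f^{-i}\alpha$ is exponentially close to $f^{-i}\sigma$. If it had length at least $2\kappa$, the stable disc of radius $1/2$ about one of its interior points would meet $\Fu_1(y^\pm)\subset K$. This contradicts \eqref{free}.

By transitivity on $\Omega$ there are integers $0<j<T$, with $j$ and $T-j$ as large as we wish, for which the open set
$$W=B(w^-,d^-/100)\cap f^{-j}B(w^+,d^+/100)\cap f^{-T}V$$
is nonempty. For $z\in W$ put $Q_\ell(z)=f^{-T}P_\ell(f^Tz)\subset\Fu_1(z)$. We take $j$ and $T-j$ so large that every $q\in Q_\ell(z)$ satisfies
\begin{equation}\label{visit}
d(q,w^-)<d^-/20,\qquad f^j\Fs_1(q)\subset B(w^+,d^+/20).
\end{equation}

\medskip
\noindent\textbf{Step 3:} \textit{Many $cu$-sheets pass through $W$.}
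Fix $z\in W$ and a $cu$-box $R$ of height one with midpoint $z$. The points $q\in Q_\ell(z)$ have the same level in $R$, so they lie on distinct $(T+\ell)$-strands of $(R,S)$. The part of such a strand above $q$ is mapped by $f^{T+\ell}$ to a free arc. By $(*)$ it is too short to reach $\Top R$. Its image therefore rises from within $5t$ of $a'$ all the way to $\Top S$.

Let $V'$ be the ball of radius $b/1000$ about a point at center distance $b/20$ above $a'$. For $e\in V'$, the disc $\Fs_1(e)$ meets the $cu$-sheet of radius one over each of these images. The intersection points lie in $f^{T+\ell}R^{\circ\circ}$. They are distinct, since their $u$-projections to $S$ are distinct. By transitivity on $M$, we can choose $e$ and $T'$ so that $E=f^{T'}\Fs_1(e)$ lies in $W$ or in $\iota W$. In the second case replace $R,E$ by $\iota R,\iota E$. We obtain $E\subset W$ and $c'>0$ with
\begin{equation}\label{emit}
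\#(E\cap f^mR^{\circ\circ})\ge c'e^{mh}\qquad\text{for all }m\in\cT':=\cT+T+T'.
\end{equation}

\medskip
\noindent\textbf{Step 4:} \textit{Too many strands.}
Let $n=m+T+\ell$ with $m\in\cT'$ and $\ell\in\cT$. To each pair $(z,q)$, with $z\in E\cap f^mR^{\circ\circ}$ and $q\in Q_\ell(z)$, associate the $n$-strand of $(R,S)$ through $f^{-m}q$. By \eqref{emit} there are at least $c''e^{nh}$ such pairs, with $c''>0$ independent of $m$ and $\ell$.

\emph{For fixed $m$ and $n$, different pairs give different strands.} Suppose that $(z_1,q_1)$ and $(z_2,q_2)$ give the same strand. By $(*)$ and \eqref{visit}, the part of its $m$-th iterate between $q_1$ and $q_2$ is shorter than $3\kappa$. The $cu$-sheet over this part contains $z_1$ and $z_2$, and meets $E$ at most once. So $z_1=z_2$. Then $q_1,q_2$ lie on one short center arc and in one unit unstable disc, so $q_1=q_2$.

\emph{For fixed $n$, two values $m_1<m_2$ give different strands if $m_2-m_1$ exceeds a fixed constant.} Suppose that the associated points $x_1=f^{-m_1}q_1$ and $x_2=f^{-m_2}q_2$ lie on one strand. Let $\beta$ be the preimage under $f^n$ of the root chosen for $q_1$. It is a center arc in $f^{-n}S$ rising from some point $x_0$ to $x_1$. By construction, $f^nx_0$ is within unstable distance $1$ of a point whose orbit, at time $m_1+T$, is within stable distance $1$ of $\supp\mu$. Since $m_2-m_1$ and $n-m_2-j$ are large, both $f^{m_2}x_0$ and $f^{m_2+j}x_0$ lie within $\kappa$ of $\supp\mu$. So both are at distance greater than $90\kappa$ from $w^-$ and $w^+$.

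If $x_2$ equals $x_1$ or lies above it, continue $\beta$ along the strand up to $x_2$. The $n$-th iterate of this arc is free. At time $m_2+j$ its upper end is within $d^+/20$ of $w^+$, and its lower end is $f^{m_2+j}x_0$. This contradicts $(*)$.

If $x_2$ lies below $x_1$, let $\sigma$ be the $m_2$-th iterate of the part of the strand from $x_2$ to $x_1$. Its lower end is $q_2$, so it is shorter than $3\kappa$ by $(*)$. The arc $f^{m_2}\beta$ has the same upper end as $\sigma$, and is therefore longer than $50\kappa$. Both arcs lie in the embedded manifold $f^{m_2-n}S$, which contains the sheet $\Fs_1(\sigma)$. Followed downward, $f^{m_2}\beta$ must leave this sheet through its bottom, at a point $q'\in\Fs_1(q_2)$. Consider the part of $f^{m_2}\beta$ below $q'$, and apply $f^j$ to it. By \eqref{visit} its upper end is within $d^+/20$ of $w^+$, while its lower end is $f^{m_2+j}x_0$. This again contradicts $(*)$.

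To finish, let $\rho>0$ be the upper density of $\cT'$. Choose $\ell_1,\dots,\ell_k\in\cT$ whose differences exceed the constant above. Averaging over $n$, we find $n$ such that $n-T-\ell_i\in\cT'$ for at least $\rho k/2$ indices $i$. Then $Z_n(R,S)\ge c''(\rho k/2)e^{nh}$. For large $k$ this contradicts Corollary \ref{Z}.
\end{proof}

We need two consequences of Proposition \ref{nb}(a).

\begin{lemma}\label{two}
Let $\mu\ne\nu$ belong to $\cE^u$. If both sides of $\nu$ are forward absorbing, then $\supp\nu\not\subset\supp\mu$.
\end{lemma}

\begin{proof}
Both sides avoid $K^u_\mu$, by Proposition \ref{nb}(b). So there are $\epsilon\in(0,1)$ and a set of curves of positive $\hat\nu$-measure for which $\Fs_1(\gamma(t))$ misses $K^u_\mu$ whenever $0<|t|<\epsilon$. We may assume that their base points lie in an open ball $U$ of radius $\epsilon/100$. If $\supp\nu\subset\supp\mu$, then $A=U\cap\supp\mu$ has positive $\mu$-measure. For $x\in A$, the disc $\Fu_1(x)\subset K^u_\mu$ meets the $cs$-sheet of each of these curves at a level in $(-\epsilon,\epsilon)$. That level must be $0$, contrary to Proposition \ref{nb}(a).
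\end{proof}

We call $\mu\in\cE$ a positive or negative \emph{fold measure} if almost every point is a fold of that sign.

\begin{lemma}\label{iso}
If $\mu,\nu\in\cE$ are isolated in the same set $Y$, then either $\mu=\nu$, or they are fold measures of opposite signs.
\end{lemma}

\begin{proof}
Both measures belong to $\cE^u$ by Lemma \ref{LY}. Suppose they are not fold measures of opposite signs. We may then assume that neither is a negative fold measure.

By Lemma \ref{fold}(1), for one side of $\mu$ there are $\epsilon\in(0,1)$ and a compact set $\widehat A$ of curves, of positive measure, which satisfy $\gamma(0)\in Y$, miss $Y$ on $(0,\epsilon)$, and meet $\Omega$ on $(0,\epsilon/2)$. Take $\gamma_0$ in the support of the measure restricted to $\widehat A$, and $s_0\in(0,\epsilon/2)$ with $\gamma_0(s_0)\in\Omega$. Reduce $\widehat A$ so that its base points are within $s_0/100$ of $\gamma_0(0)$, and put $U=B(\gamma_0(s_0),s_0/100)$. Define $\widehat B$ and $U'$ for $\nu$ in the same way. By transitivity on $\Omega$ there are $z\in U$ and $T$ with $f^T\Fs_1(z)\subset U'$.

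Given $\gamma\in\widehat A$, $s$-project $z$ to the $cu$-sheet of $\gamma$. From the projected point, descend along a center arc $\sigma$ in this sheet to a point $x'\in\Fu_1(\gamma(0))$. Since $Y$ is $su$-saturated, $\sigma$ meets $Y$ only at $x'$. So $f^T\sigma$ descends from $U'$ and ends at the first point where it meets $Y$. For every $\gamma'\in\widehat B$, this happens exactly when its $u$-projection to the $cs$-sheet of $\gamma'$ reaches level $0$. Hence $\Fu_1(f^Tx')$ meets $\Fs_1(\gamma'(0))$ for all $\gamma'\in\widehat B$. This disc lies in $\Fu_L(f^T\gamma(0))$, with $L$ independent of $\gamma$. Proposition \ref{nb}(a) gives $\mu=\nu$.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}

\begin{proposition}\label{one}
Among the elements of $\cE$ which are not fold measures, at most one has a forward absorbing side, and at most one has a backward absorbing side.
\end{proposition}

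\begin{proof}
By symmetry it suffices to prove the first assertion. Suppose $\mu\neq\nu$ are two such measures with a forward absorbing side. They belong to $\cE^u$ by Lemma \ref{LY}. The folds form a $u$-saturated set of zero $\mu$-measure, so the points which are not folds are dense in $K^u_\mu$. The same holds for $\nu$. Propositions \ref{nb}(b) and \ref{incl} give
$$K^u_\mu\subset\supp\nu\subset K^u_\nu\subset\supp\mu .$$
Thus the two measures have the same support $Y$, and $Y$ is $u$-saturated.

By Lemma \ref{two}, neither measure has both sides forward absorbing. By Lemma \ref{sides}, the other side of each is backward absorbing. The argument above, applied to $f^{-1}$, shows that $Y$ is also $s$-saturated. Proposition \ref{nb}(b), used for $f$ on one side and for $f^{-1}$ on the other, now shows that $\mu$ and $\nu$ are isolated in $Y$. This contradicts Lemma \ref{iso}.
\end{proof}

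\subsection{Proof of Theorem \ref{A}}
If there is no fold measure, Lemma \ref{sides} and Proposition \ref{one} give $\#\cE\le2$. This covers cases (a) and (b).

Suppose there is a fold measure $\mu$. Fold measures are isolated in $X$, so by Lemma \ref{iso} there is at most one of each sign. Replacing $f$ by $f^{-1}$ if necessary, we may assume that $\mu$ has a forward absorbing side.

Let $\nu\in\cE$ be a measure which is not a fold measure, and suppose that both its sides are forward absorbing. Then $\mu,\nu\in\cE^u$, and the forward absorbing side of $\mu$ avoids $K^u_\nu$ by Proposition \ref{nb}(b). Proposition \ref{incl} gives $\supp\nu\subset\supp\mu$, contrary to Lemma \ref{two}. Hence every such $\nu$ has a backward absorbing side. By Proposition \ref{one} there is at most one of them, and $\#\cE\le3$. \qed

\subsection{Proof of Theorem \ref{B}}
By \eqref{min} and compactness, for each nonempty open set $U$ there is $k$ such that every sufficiently large unstable disc meets $\bigcup_{|i|\le k}f^iU$. So $f$ is transitive. There are no folds, and $\#\cE\le2$. Suppose that $\#\cE=2$. By Lemma \ref{sides} and Proposition \ref{one}, one element $\mu^-$ has a forward absorbing side, and the other, $\mu^+$, has a backward absorbing side.

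If $\lambda_c(\mu^+)\le0$, then $\mu^+\in\cE^u$. By Proposition \ref{nb}(b) a side of $\mu^-$ would avoid $K^u_{\mu^+}=M$, which is impossible. So $\lambda_c(\mu^+)>0$.

Next we show that $\supp\mu^-=M$. Step 1 of Proposition \ref{incl}, with $K=\emptyset$, provides a nonempty open set $V\subset M$ and an infinite set $\cT$ such that $\sep(f^\ell\Fu_1(z))\ge ce^{\ell h}$ for $z\in V$ and $\ell\in\cT$. Suppose that $O$ is a nonempty open set at positive distance from $\supp\mu^-$. By transitivity there are $T$ and a nonempty open set $O'\subset f^{-T}V$ such that $f^{-T}\Fu_1(f^Tz)\subset O$ for all $z\in O'$. Since $K^u_{\mu^-}=M$, there are $L$ and a nonempty relatively open set $A\subset\supp\mu^-$ such that $\Fu_{L-1}(x)$ meets $O'$ for all $x\in A$.

Let $\ell_i$ enumerate $T+\cT$, and put $F_i=f^{\ell_i}O$. Condition (i) of Lemma \ref{branch} holds by construction. Condition (ii) holds because backward orbits of points at bounded unstable distance from $\supp\mu^-$ approach this set uniformly. This contradiction shows that $\supp\mu^-=M$.

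Finally, if $\lambda_c(\mu^-)\ge0$, then Lemma \ref{LY} and Proposition \ref{nb}(b), applied to $f^{-1}$, show that a side of $\mu^+$ avoids $K^s_{\mu^-}=M$. This is impossible, so $\lambda_c(\mu^-)<0$. \qed

\end{document}
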